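\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem*{main}{Main Theorem}
\newtheorem*{coloring}{Coloring Lemma}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\cM}{\mathcal M}\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}\newcommand{\wS}{\widetilde S}
\DeclareMathOperator{\var}{var}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\begin{document}
\title{On spectral multiplicities of induced transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An ergodic transformation without a countable Lebesgue component is shown to
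induce, for each non-empty $E\subset\N\cup\{\infty\}$, a mixing transformation
with singular spectrum whose set of spectral multiplicities is $E$. In an
arbitrary Kakutani equivalence class, either all non-empty sets of
multiplicities occur, or exactly those that contain $\infty$.
\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be an ergodic invertible transformation of a standard non-atomic
probability space $(X,\mu)$, and let $U_Tf:=f\circ T$. We write
$\cM(T)\subset\N\cup\{\infty\}$ for the essential range of the multiplicity
function of $U_T$ on $L^2_0(X,\mu)$. We say that $T$ has a \emph{countable
Lebesgue component} if $U_T$ has Lebesgue spectrum of infinite multiplicity on
some invariant subspace. If $\mu(A)>0$, then $T_A$ denotes the \emph{induced}
(first return) transformation of $A$. Two transformations are \emph{Kakutani
equivalent} if they induce isomorphic ones.

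The spectral multiplicity problem asks which sets are of the form $\cM(S)$. We
study a stronger form of it, in which the orbits of $S$ and their order are
prescribed:
\begin{itemize}
\item[---] \emph{Given $T$, which sets are of the form $\cM(T_A)$?}
\end{itemize}

For the unconstrained problem, the sets containing $1$ were realized in
\cite{KL}. Developing \cite{KaL}, Danilenko realized every subset of $\N$
containing $2$, first by a weakly mixing transformation \cite{Da2} and then by
a mixing one \cite{Da3}. The set $\{2\}$ was obtained in \cite{Ag1} and
\cite{Ry1}, the sets $\{n\}$ in \cite{Ag2} (with mixing in \cite{Ti}), the
sets $n\cdot(M\cup\{1\})$ in \cite{Da1}, and the sets $\{p,q,pq\}$ in
\cite{Ry2}. Further families are described in the survey \cite{Da4}. In these
works multiplicity comes from a symmetry of a specially built system, such as
a group extension, a Cartesian product or an auxiliary group action.

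As for inducing, every ergodic $T$ induces weakly mixing \cite{Co} and mixing
\cite{FO} transformations. It also induces Lebesgue maximal spectral type
\cite{dR}, and even countable Lebesgue spectrum \cite{AFT}; see also
\cite[Section~9]{KnL}. Thus $\{\infty\}$ is always of the form $\cM(T_A)$. On
the other hand, if $T$ has positive entropy, then every transformation Kakutani
equivalent to $T$ has a countable Lebesgue component, so $\infty$ cannot be
avoided. We show that such a component is the only obstruction.

\begin{main}
Let $T$ be ergodic and let $E$ be a non-empty subset of $\N\cup\{\infty\}$.
\begin{enumerate}
\item[(i)] Suppose that some transformation Kakutani equivalent to $T$ has no
countable Lebesgue component. Then there is a set $A$ such that $T_A$ is
mixing, has singular spectrum, and $\cM(T_A)=E$.
\item[(ii)] Otherwise, $E=\cM(T_A)$ for some $A$ if and only if $\infty\in E$.
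In this case too $T_A$ can be chosen mixing.
\end{enumerate}
\end{main}

Part (i) applies to every $T$ with singular spectrum, in particular to every
rigid $T$, and to every $T$ with $\infty\notin\cM(T)$. Already for one
irrational rotation it contains the main theorem of \cite{Da2}, without the
condition $2\in E$. Its main content, however, is that the realization can be
made inside any of these Kakutani classes. Part (ii) applies to every $T$ of
positive entropy. We do not know whether it applies to any $T$ of zero entropy.

We cannot count on symmetries in a prescribed Kakutani class, so we construct a
spectral decomposition $b_1,b_2,\dots$ directly. At each step we slide long
pieces of orbits by relatively small amounts, which are driven by a random
rotation of a torus. A combinatorial lemma lets us choose the law of this
rotation so that prescribed groups of harmonics share a spectral measure, while
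different groups become spectrally disjoint. This puts one more function into
the invariant subspace generated by $b_1,\dots,b_m$ and keeps their cyclic
subspaces orthogonal. The step requires singular spectrum, which is supplied by
a category argument in Section~3.

Random modification of orbits by means of Rokhlin towers goes back to
\cite{FO} and is the basis of \cite{dR} and \cite{AFT}. The recent construction
of simple Lebesgue spectrum \cite{Op} also separates colored harmonics at a
fine frequency scale and then corrects a vector to restore its spectral
measure. The separation mechanism used there (smooth twists and many small
biases) is different from ours.

\section{Coloring lemma}

The next statement is an elementary random analogue of the generalized von
Neumann theorem for pairwise independent linear forms (cf.\ \cite{GT}). The
norm of a measure is its total variation.

\begin{coloring}
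Let $\cC$ be a finite set, let $\kappa_1,\dots,\kappa_s\in\Z^N$ be non-zero and
pairwise non-proportional, and let $\gamma>0$. Denote by $\rho_i$ the law of
$\kappa_i\cdot a$ for $a$ uniformly distributed in $\{-L,\dots,L\}^N$. If $L$
is large, there is an even map $\chi:\Z\to\cC$ such that the measures
$\rho_{i,c}:=\#\cC\cdot1_{\{\chi=c\}}\rho_i$ have the following properties:
\begin{enumerate}
\item[(i)] $\bigl|\|\rho_{i,c}\|-1\bigr|<\gamma$ for all $i$ and $c$;
\item[(ii)] for any probability vectors $(w_{i,c})_{c\in\cC}$, $1\le i\le s$,
there is a probability on $\{-L,\dots,L\}^N$ under which, for each $i$, the law
of $\kappa_i\cdot a$ is within $\gamma$ of $\sum_cw_{i,c}\rho_{i,c}$.
\end{enumerate}
\end{coloring}

\begin{proof}
Choose $\chi(v)=\chi(-v)$, $v\ge0$, independently and uniformly in $\cC$. Then
$\|\rho_{i,c}\|$ has mean $1$ and variance $O(1/L)$. So (i) holds with
probability tending to $1$.

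By convexity it suffices to prove (ii) in the finitely many cases where each
$(w_{i,c})_c$ is concentrated at one color $c_i$. Put
$Y_i(a):=\#\cC\cdot1_{\{\chi(\kappa_i\cdot a)=c_i\}}$, and let $\pi$ have
density $\prod_iY_i$ with respect to the uniform distribution. Fix $i$, put
$Y:=\prod_{j\ne i}Y_j$, and let $\overline Y(v)$ be the average of $Y$ over
$\{\kappa_i\cdot a=v\}$. The image of $\pi$ under $\kappa_i$ is
$\overline Y\rho_{i,c_i}$.

Let $a,a'$ be uniform and conditionally independent given
$\kappa_i\cdot a=\kappa_i\cdot a'$. Then
\[
\E_\chi\int(\overline Y-1)^2\,d\rho_i=\E_{a,a'}\E_\chi(Y(a)-1)(Y(a')-1).
\]
The inner expectation is bounded. It vanishes if the $2(s-1)$ numbers
$|\kappa_j\cdot a|$, $|\kappa_j\cdot a'|$, $j\ne i$, are distinct. A
coincidence involving only $a$, or only $a'$, has probability $O(1/L)$. Given
$a$ with $\kappa_i\cdot a=v$, the conditions $\kappa_i\cdot a'=v$ and
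$\kappa_{j'}\cdot a'=\pm\kappa_j\cdot a$ leave at most $2(2L+1)^{N-2}$ choices
of $a'$. Their conditional probability is thus at most
$2(2L+1)^{-2}/\rho_i(v)$. Since $\rho_i$ has $O(L)$ atoms, this averages to
$O(1/L)$.

Hence $\|\overline Y\rho_{i,c_i}-\rho_{i,c_i}\|\to0$ in probability. In
particular $\|\pi\|\to1$ in probability, and it remains to normalize $\pi$.
\end{proof}

\section{Spectral matrices, models, windows}

Let $\T:=\R/\Z$, let $\lambda$ be Lebesgue measure on $\T$, and let
$e(\theta):=e^{2\pi i\theta}$. The symbol $\|\cdot\|$ denotes the $L^2$-norm of
a function, the trace norm of a matrix, and the corresponding total variation
of a matrix-valued measure. A function is \emph{simple} if it takes finitely
many values.

A \emph{process} is a pair $(S,f)$, where $S$ is a probability preserving
transformation, not necessarily ergodic, and $f$ is a square integrable
function with values in $\R^m$. We write $U$ for the Koopman operator when $S$
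is clear. The \emph{spectral matrix} $\Sigma_f=\Sigma_{f,S}$ is defined by
\[
\E\bigl(U^nf\cdot f^*\bigr)=\int e(n\theta)\,d\Sigma_f(\theta),\qquad n\in\Z.
\]
The same definition applies to complex $f$. For scalar $f$ we write
$\sigma_f$. We have $\Sigma_{p(U)f}=p\,\Sigma_f\,p^*$ for matrix multipliers
$p(\theta)$, and
\begin{equation}\label{lip}
\|\Sigma_f-\Sigma_g\|\le\|f-g\|(\|f\|+\|g\|).
\end{equation}
The spectral matrix of a process is positive and \emph{real}, by which we mean
that $\Sigma(-B)=\overline{\Sigma(B)}$. We will use the Powers--St{\o}rmer
inequality \cite{PS}: $\tr(F^{1/2}-G^{1/2})^2\le\|F-G\|$ for positive matrices
$F,G$.

\begin{lemma}\label{correct}
Let $(S,g)$ be a process and let $\Sigma$ be a real positive matrix measure of
the same size as $\Sigma_g$. On the product of $S$ with a Gaussian system there
is a real $g'$ with $\Sigma_{g'}=\Sigma$ and
$\|g'-g\|^2\le\|\Sigma-\Sigma_g\|$.
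\end{lemma}

\begin{proof}
Write $\Sigma_g=F\sigma$ and $\Sigma=G\sigma$ with $\sigma$ finite and
symmetric. Let $P(\theta)$ be the projection onto $\ker F(\theta)$. Take an
independent centered Gaussian process $w_0$ with spectral matrix $P\sigma$. Put
$w:=F^{-1/2}(U)g+w_0$, the inverse being taken on the range of $F$. Then
$\Sigma_w=I\sigma$ and $g=F^{1/2}(U)w$. Set $g':=G^{1/2}(U)w$ and apply the
Powers--St{\o}rmer inequality.
\end{proof}

For ergodic transformations $S,S'$ of $(X,\mu)$ put
\[
d(S,S'):=\inf\{1-\mu(A)\mid S_A=S'_A\},
\]
with $d=1$ if there is no such $A$. This is a metric, and
$\mu(S\ne S')\le3d(S,S')$. It is complete. Indeed, suppose that $S_n$ and
$S_{n+1}$ induce the same map on $A_n$, where $\sum(1-\mu(A_n))<\infty$. Then
$S_n$ converges uniformly to some $S$, which induces the same map as $S_n$ on
$\bigcap_{k\ge n}A_k$. So $S$ is ergodic and $d(S_n,S)\to0$.

Let $\cK=\cK(T)$ be the $d$-closure of the conjugacy class of $T$. It is
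complete and invariant under conjugation. For each $S\in\cK$ there are sets
$C,D$ of equal measure with $S_C\cong T_D$.

We write $(S_n,f_n)\Rightarrow(S,g)$ if for each $\ell$ the law of
$(f_n\circ S_n^i)_{0\le i<\ell}$ tends to that of $(g\circ S^i)_{0\le i<\ell}$
in the quadratic Wasserstein metric $W_2$. In this case the spectral matrices
converge weakly and the functions $|f_n|^2$ are uniformly integrable. Put
\[
D_\Delta(\theta):=\Delta^{-1}\sum_{0\le s<\Delta}e(s\theta),\qquad
A_\Delta:=D_\Delta(U).
\]
A sequence $(S_n)$ in $\cK$ is \emph{uniformly ergodic} if
$\sup_n\|D_\Delta(U_{S_n})h\|\to0$ as $\Delta\to\infty$ for each bounded
$h\in L^2_0(X,\mu)$.

Let $S\in\cK$ and let $f:X\to\R^m$ be simple. Let $\wS=S\times R$, where $R$ is
any measure preserving transformation of a standard probability space
$(Z,\nu)$. A \emph{lag} is a bounded measurable map $t:X\times Z\to\Z$. We set
\[
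\var t:=\|t\circ\wS-t\|_1,\qquad f^t(x,z):=f(S^{t(x,z)}x).
\]
For $0<\eps<1$, a process $(\wS,g)$ is an \emph{$\eps$-model} of $(S,f)$ if
there is a lag $t$ with
\[
(1+\|f\|_\infty)\sqrt{\var t}<\eps\quad\text{and}\quad\|g-f^t\|<\eps.
\]

\begin{lemma}\label{model}
Let $(\wS,g)$ be an $\eps$-model of $(S,f)$. There are a uniformly ergodic
sequence $(S_n)$ in $\cK$ and simple functions $f_n$ with values in the range
of $g$ such that
\[
(S_n,f_n)\Rightarrow(\wS,g),\qquad d(S_n,S)<\eps,\qquad\|f_n-f\|<3\eps.
\]
\end{lemma}

\begin{proof}
Fix $\delta$ and $N$ with $\var t+2\|t\|_\infty/N<\delta$ and
$(1+\|f\|_\infty)\sqrt\delta<\eps$. By approximation and a diagonal argument,
with $\delta$ and $N$ unchanged, we may assume that $t$, $g$ and $f^t$ are
measurable with respect to a product $P\times P'$ of finite partitions.

Take a Rokhlin tower for $S$ of height $nN$ and measure greater than $1-1/n$.
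On its base choose a map $\zeta$ to $Z$ which has law $\nu$ and is independent
of the $P$-name of length $nN$. Extend $\zeta$ up the tower by
$\zeta(S^ix):=R^i\zeta(x)$, and arbitrarily elsewhere. Put
$t_n(x):=t(x,\zeta x)$ and $g_n(x):=g(x,\zeta x)$. Then
\[
(S,(t_n,g_n,f\circ S^{t_n}))\Rightarrow(\wS,(t,g,f^t)).
\]

Cut each fiber of the tower into blocks of $N$ consecutive points. Number the
points of a block by $1,\dots,N$ and put $\varphi(i):=i+t_n(i)$. Call $i$ a
\emph{record} if $\varphi(i)>\varphi(i')$ for all $i'<i$. The running maximum
of $\varphi$ grows only at records, each time by at most
$1+(t_n(i)-t_n(i-1))_+$. Its total growth is at least $\varphi(N)-\varphi(1)$.
Hence there are at most $\sum_i|t_n(i)-t_n(i-1)|$ non-records. Moreover,
$\varphi$ sends at most $2\|t\|_\infty$ records out of the block. Let
$G\subset X$ consist of the remaining records of all blocks. Then
$\mu(G)>1-\delta$ for large $n$.

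Extend $S^{t_n}|_G$ to a permutation of each block by matching the unused
points in increasing order, and by the identity off the tower. We obtain a
$\mu$-preserving bijection $\psi$ which preserves the orbits and is order
preserving on $G$. Put $S_n:=\psi S\psi^{-1}$ and $f_n:=g_n\circ\psi^{-1}$.
Then $S_n$ and $S$ induce the same map on $\psi G$, and
\[
\|f_n-f\|=\|g_n-f\circ\psi\|\le\|g_n-f\circ S^{t_n}\|+2\|f\|_\infty\sqrt\delta
<3\eps
\]
for large $n$. Since $\psi$ permutes each block,
$\|D_\Delta(U_{S_n})h\|\le\|D_\Delta(U_S)h\|+4N\|h\|_\infty/\Delta$. This gives
uniform ergodicity.
\end{proof}

Any further square integrable function on the model can be carried along in
Lemma~\ref{model}: append a small multiple of it to $g$, append $0$ to $f$, and
rescale afterwards.

We now describe the basic models. A pair $(\Delta,\ell)$ is
\emph{$\eps$-admissible} for a bounded process $(S,f)$ if
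\[
3(1+\|f\|_\infty)\sqrt{\Delta/\ell}+\|A_\Delta f\|<\eps.
\]
Suppose that $Z$ has a coordinate in $\Z/\ell\Z$ to which $R$ adds $1$. A
\emph{window} is a piece of an $\wS$-orbit along which this coordinate runs
through $0,\dots,\ell-1$. Given a lag $t$ with values in $\{0,\dots,\Delta-1\}$
which is constant on windows, put
\begin{equation}\label{window}
g:=\sum_{0\le s<\Delta}U^s\bigl(f\cdot(1_{\{t=s\}}-\Delta^{-1})\bigr).
\end{equation}
The function $g+A_\Delta f$ is bounded by $2\|f\|_\infty$. It equals $f^t$
except on the last $\Delta$ points of each window. Also
$\var t\le\Delta/\ell$. So $(\wS,g)$ is an $\eps$-model of $(S,f)$ whenever
$(\Delta,\ell)$ is $\eps$-admissible.

For any process consider the random vectors
\[
\widehat f_\ell(\theta):=\ell^{-1/2}\sum_{0\le i<\ell}e(-i\theta)U^if.
\]
Then $\E\,\widehat f_\ell\widehat f_\ell^{\,*}=\Sigma_f*K_\ell$, where $K_\ell$
is the Fej\'er kernel. We put
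\begin{equation}\label{F}
F:=(1-|D_\Delta|^2)(\Sigma_f*K_\ell).
\end{equation}

\begin{lemma}\label{clt}
Let $R$ be the tower of height $\ell$ over a Bernoulli shift, and let the
values of $t$ on successive windows be independent and uniform in
$\{0,\dots,\Delta-1\}$. Then the function \eqref{window} has spectral matrix
$F\lambda$. If $S$ is weakly mixing and $\theta$ is irrational, then, as
$\ell'\to\infty$, the law of $\widehat g_{\ell'}(\theta)$ tends in $W_2$ to the
circular complex Gaussian law with covariance $F(\theta)$.
\end{lemma}

\begin{proof}
Condition on $x$ and on the coordinate $i\in\Z/\ell\Z$. The windows start at
the times $n_j=j\ell-i$ and carry lags $t_j$. The sequence $(U^ng)_n$ is a sum,
over the windows, of independent centered sequences with supports of bounded
length. So $\Sigma_g$ has a polynomial density. With
$N=\lfloor\ell'/\ell\rfloor$ we have
\[
\widehat g_{\ell'}(\theta)=N^{-1/2}\sum_{0\le j<N}e(-n_j\theta)
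\bigl(e(t_j\theta)-D_\Delta(\theta)\bigr)\widehat f_\ell(\theta)(S^{n_j}x)
+O(N^{-1/2}).
\]
Taking second moments shows that this density is $F$.

Let $S$ be weakly mixing. The conditional covariance of the sum tends to
$F(\theta)$ by the ergodic theorem for $S^\ell$. Its conditional
pseudo-covariance is an ergodic average twisted by $e(-2j\ell\theta)$, so it
tends to $0$ in probability. Lindeberg's theorem completes the proof.
\end{proof}

\section{Generic singularity}

\begin{prop}\label{generic}
The weakly mixing transformations are residual in $\cK(T)$. If $T$ has no
countable Lebesgue component, then so are the transformations with singular
spectrum.
\end{prop}

\begin{proof}
For a simple real $f\in L^2_0(X,\mu)$ and $\eps>0$, the set of $S$ such that
all atoms of $\sigma_{f,S}$ have mass less than $\eps$ is open. It is dense by
Lemmas~\ref{clt} and~\ref{model} and \eqref{lip}. This proves the first claim.

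The functions $S\mapsto\|\sigma_{f,S}-u\lambda\|$, with complex $f\in L^2(\mu)$
and $u\in L^1(\lambda)$, are lower semicontinuous. By Baire's theorem,
separability and \eqref{lip}, they have a residual set of common continuity
points. Fix such a point $S$. Then
\begin{equation}\label{cont}
\sigma_{f,S}\ll\lambda\quad\text{implies}\quad
\|\sigma_{f,S'}-\sigma_{f,S}\|\to0\ \text{ as }S'\to S.
\end{equation}
Suppose that the spectrum of $S$ is not singular, and take a real $f\ne0$ with
$\sigma_f\ll\lambda$. We will show that $T$ has a countable Lebesgue component.

Fix $q$ and consider the transformation $(x,i)\mapsto(Sx,i+1)$ of
$X\times\Z/q\Z$. Let $C_n$ and $C_n'$ be disjoint subsets of this space. Assume
that both sequences are \emph{almost invariant}, that is,
$\|U1_{C_n}-1_{C_n}\|\to0$ and likewise for $C_n'$. We claim that for
$s\in\{0,1\}$ the spectral measures of
\[
g_n:=f1_{C_n}+U^s(f1_{C_n'})
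\]
form a norm precompact sequence.

Given $\eps$, choose a simple $\bar f$ with $\|\bar f-f\|<\eps$, and $\Delta$
with $\|A_\Delta f\|<\eps$. By Lemma~\ref{model}, \eqref{lip} and
\eqref{cont}, there is $\delta>0$ such that
$\|\sigma_{\bar f^t}-\sigma_f\|=O(\eps)$ for every lag with $\var t<\delta$.
Using a Rokhlin tower, choose on an independent Bernoulli system a function
$\tau$ which is uniformly distributed in $\{0,\dots,\Delta-1\}$ and has
$\var\tau<\delta$. Let $t_n$ equal $0$ on $C_n$, $s$ on $C_n'$, and $\tau$ on
the remaining set $C_n''$. Then $\var t_n<\delta$ for large $n$, and
\[
\bar f^{t_n}=\bigl(1_{C_n}\bar f+1_{C_n'}U^s\bar f+1_{C_n''}A_\Delta\bar f\bigr)
+\sum_{0\le j<\Delta}(1_{C_n''}U^j\bar f)\otimes(1_{\{\tau=j\}}-\Delta^{-1}).
\]
The bracket and the sum lie in orthogonal invariant subspaces. The bracket is
within $O(\eps)$ of $g_n$ for large $n$. The spectral measure of the sum is a
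finite sum of convolutions of uniformly bounded measures with fixed
$L^1$-functions, so it stays in a norm compact set. Hence $\sigma_{g_n}$ is
eventually within $O(\eps)$ of a norm compact set. The claim follows.

Taking one of the two sets empty, we see that $(\sigma_{f1_{C_n}})$ and
$(\sigma_{f1_{C_n'}})$ are precompact. Let $\xi_n$ be the cross-spectral
measure of $f1_{C_n'}$ and $f1_{C_n}$. By the claim,
$\operatorname{Re}\xi_n$ and $\operatorname{Re}(e(\theta)\xi_n)$ are
precompact, and hence so is $\sin(2\pi\theta)\xi_n$. Put
$f_0:=Uf-U^{-1}f\ne0$. By almost invariance, the spectral matrices of
$(f_01_{C_n},f_01_{C_n'})$ form a norm precompact sequence.

Fix $r\in\N$ and $\alpha\in q^{-1}\Z$. Split a Rokhlin tower for $S$ of height
$n$ and measure greater than $1-1/n$ into $r$ columns of equal width. Let
$\phi_{n,j}$ equal $e(k\alpha)$ on the $k$-th level of the $j$-th column, and
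$0$ off that column. The functions $\phi_{n,j}(x)e(-i\alpha)$ on
$X\times\Z/q\Z$ are fixed linear combinations of the indicators of $rq$
disjoint almost invariant sets. The factor $e(-i\alpha)$ only translates
spectral measures. So the spectral matrices of $(f_0\phi_{n,j})_{j=1}^r$ are
norm precompact. By ergodicity, $|\phi_{n,j}|^2\to1/r$ weakly. Therefore these
matrices converge weakly, and thus in norm, to
$r^{-1}(\sigma_{f_0}*\delta_\alpha)I_r$.

The rank of the Lebesgue density of a spectral matrix is a.e.\ at most the
multiplicity of the absolutely continuous part of the operator. Rank is lower
semicontinuous. So for $S$ this multiplicity is at least $r$ a.e.\ on
$\alpha+\{d\sigma_{f_0}/d\lambda>0\}$. Since $r$ and the rational number
$\alpha$ are arbitrary, $S$ has a countable Lebesgue component.

Now take $g$ with $\Sigma_{g,S}=\lambda I_r$, and conjugates $S_n$ of $T$ with
$S_n\to S$. By \eqref{cont} and polarization,
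$\Sigma_{g,S_n}\to\lambda I_r$ in norm. The same rank argument shows that $T$
has a countable Lebesgue component.
\end{proof}

\section{Inductive step}

Fix a non-empty $E\subset\N\cup\{\infty\}$ and positive numbers $l_k$,
$k\in E$, with sum $1/2$. Identify $\T$ with $[-1/2,1/2)$ and put
\[
\Theta_j:=\Bigl\{\theta\Bigm||\theta|\le\sum_{k\in E,\ k\ge j}l_k\Bigr\},\qquad
\Pi_m:=\operatorname{diag}(1_{\Theta_1},\dots,1_{\Theta_m}).
\]
Then $\T=\Theta_1\supset\Theta_2\supset\cdots$. Off a countable set, the
function $\sum_j1_{\Theta_j}$ takes values in $E$. It takes each value in $E$
on some interval.

Fix $m$. Let $\cG_\theta$ be the cone of $(m+1)\times(m+1)$ matrices
\[
s\begin{pmatrix}I_m\\v^*\end{pmatrix}\Pi_m(\theta)
\begin{pmatrix}I_m&v\end{pmatrix},\qquad s\ge0,\quad v\in\C^m.
\]
A matrix measure is \emph{good} if it is real and absolutely continuous, and
its density lies in $\cG_\theta$ for a.e.\ $\theta$. Suppose that $(b,h)$ takes
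values in $\R^m\times\R$ and has a good spectral matrix. Then
$\Sigma_b=\Pi_m\sigma$ for a scalar measure $\sigma$, and $h$ lies in the
closed invariant subspace generated by the coordinates of $b$.

For a square integrable random vector $\xi\in\C^{m+1}$ we set
\[
\Gamma_\theta(\xi):=\inf_c\E\dist\bigl(\E(\xi\xi^*\mid c),\cG_\theta\bigr),
\]
where $c$ runs over the finite-valued random variables coupled with $\xi$. Then
$\Gamma_\theta(\xi)\le\|\xi\|^2$, and for every coupling of $\xi$ and $\zeta$,
\begin{equation}\label{gam}
|\Gamma_\theta(\xi)-\Gamma_\theta(\zeta)|\le\E\|\xi\xi^*-\zeta\zeta^*\|
\le\|\xi-\zeta\|(\|\xi\|+\|\zeta\|).
\end{equation}
For a process with values in $\R^{m+1}$ put
$\Gamma^\ell(S,f):=\int\Gamma_\theta(\widehat f_\ell(\theta))\,d\theta$. By
\eqref{gam}, the integrand is piecewise continuous, and $\Gamma^\ell$ is
continuous with respect to $\Rightarrow$.

\begin{lemma}\label{gauss}
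Let $\xi$ be a circular Gaussian vector with covariance $F$, and let $F'$ be
the upper left $m\times m$ block of $F$. If $s\ge0$ and
$\delta^2=\|F'-s\Pi_m(\theta)\|$, then
$\Gamma_\theta(\xi)\le\delta(2\sqrt{\tr F}+\delta)$.
\end{lemma}

\begin{proof}
Write $\xi=(\xi',\xi'')$ and $\xi'=F'^{1/2}\zeta$, where $\zeta$ is standard
and jointly circular Gaussian with $\xi''$. Replacing $\xi'$ by
$\sqrt s\,\Pi_m\zeta$ changes $\xi$ by at most $\delta$ in $L^2$. By
\eqref{gam} we may therefore assume that $\delta=0$. If $s=0$, then $F$ lies in
the closure of $\cG_\theta$, and a constant $c$ suffices.

Let $s>0$. Write $\xi''=v_0^*\xi'+\eta$ with $\eta$ independent of $\xi'$.
Realize $\xi'$ as $\varrho u_I$, where $\varrho=|\xi'|$, $(u_1,\dots,u_k)$ is a
Haar distributed orthonormal basis of the range of $\Pi_m(\theta)$, and $I$ is
uniform in $\{1,\dots,k\}$. Here $\varrho$, $(u_i)$, $I$ and $\eta$ are
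independent. Put $v^*:=v_0^*+(\eta/\varrho)\sum_iu_i^*$. Then $\xi''=v^*\xi'$,
and $v$ does not depend on $I$. Hence
\[
\E\bigl(\xi\xi^*\mid\varrho,(u_i),\eta\bigr)=\frac{\varrho^2}k
\begin{pmatrix}I_m\\v^*\end{pmatrix}\Pi_m(\theta)
\begin{pmatrix}I_m&v\end{pmatrix}\in\cG_\theta.
\]
Approximating the conditioning by finite partitions, we obtain
$\Gamma_\theta(\xi)=0$.
\end{proof}

The next lemma is the core of the construction.

\begin{lemma}\label{sort}
Let $S\in\cK$ be weakly mixing with singular spectrum, let $f:X\to\R^{m+1}$ be
simple, and let $(\Delta,\ell)$ be $\eps$-admissible for $(S,f)$. Define $F$ by
\eqref{F}. Let $\gamma>0$, and let $\mathcal U$ be a weak neighborhood of
$F\lambda$. Then there are an $\eps$-model $(\wS,g)$ of $(S,f)$ and a good
measure $\Sigma$ such that
\begin{enumerate}
\item[(i)] $\|\Sigma_g-\Sigma\|<\Gamma^\ell(S,f)+\gamma$;
\item[(ii)] $\Sigma$ is carried by a symmetric set of Lebesgue measure less
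than $\gamma$;
\item[(iii)] $\Sigma_g$ is absolutely continuous and belongs to $\mathcal U$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. Colors.} Let $P$ be the partition of $X$ by the values of
$(U^if)_{0\le i<\ell}$. Let $u_p(\theta)$ be the value of
$\widehat f_\ell(\theta)$ on $p\in P$, and put $H_p:=u_pu_p^*$. Cut $[0,1/2]$
into short intervals on whose interiors $\Pi_m$ is constant. On each of them
use a variable $c$ which is almost optimal for
$\Gamma_\theta(\widehat f_\ell(\theta))$ at the midpoint, and extend by
symmetry. We obtain a finite set $\cC$, even step functions $w_{p,c}\ge0$ with
$\sum_{c\in\cC}w_{p,c}=1$, and step functions $G_c(\theta)\in\cG_\theta$ with
$G_c(-\theta)=\overline{G_c(\theta)}$, such that
\begin{equation}\label{colors}
\sum_c\int\|F_c-G_c\|\,d\lambda<\Gamma^\ell(S,f)+\gamma/2,\qquad
F_c:=\sum_p\mu(p)w_{p,c}H_p.
\end{equation}
These data are now fixed. Below, a quantity is called \emph{negligible} if it
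is made as small as we wish compared with them and with $\gamma$ and
$\mathcal U$. The sign $\approx$ means equality up to a measure of negligible
norm.

\emph{Step 2. Harmonics that record the frequency.} For $z'\in\T^r$ let
$\tau(z')$ be the number of coordinates of $z'$ in $[0,1/2)$. Consider the
function
\[
[0,1)\times\T^r\ni(z,z')\mapsto
e\bigl(\theta(\lfloor\Delta z\rfloor+\tau(z'))\bigr).
\]
Let $M_{n,k}(\theta)$ be the squared modulus of its Fourier coefficient at
$(n,k)\in\Z\times\Z^r$. Then $M_{-n,-k}(-\theta)=M_{n,k}(\theta)$ and
$\sum_{n\ne0}\sum_kM_{n,k}=1-|D_\Delta|^2$.

For fixed $\theta$, the numbers $M_{n,k}(\theta)$ form a probability
distribution. Under it the coordinates of $k$ are independent. Each equals $0$
with probability $\cos^2\pi\theta$, and equals $1$ with probability
$4\pi^{-2}\sin^2\pi\theta$. Define $\theta_k\in[0,1/2]$ by
$\cos^2\pi\theta_k=\#\{i\mid k_i=0\}/r$. Let $\theta\ne0$ and $r\to\infty$.
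Then $\theta_k\to|\theta|$ in probability, and with probability tending to $1$
some coordinate of $k$ is $\pm1$. So we can fix $r$ and a finite symmetric set
$\Lambda$ of pairs $(n,k)$, with $n\ne0$ and $k$ primitive, such that the
piecewise continuous function
\[
\mathcal E(\theta):=\sum_{n\ne0,\ (n,k)\notin\Lambda}M_{n,k}(\theta)
+\sum_{(n,k)\in\Lambda}M_{n,k}(\theta)\max_{p,c}|w_{p,c}(\theta_k)-w_{p,c}(\theta)|
\]
has negligible integral with respect to $\lambda$.

\emph{Step 3. A common singular measure.} The transformation $V:=S^\ell$ is
ergodic. Choose $J$ such that
$\|J^{-1}\sum_{0\le j<J}1_p\circ V^j-\mu(p)\|_1$ is negligible for each $p$.
Let $Q$ be a finite partition refining $\bigvee_{0\le j<J}V^{-j}P$. For
$q\in Q$ let $p(j,q)$ be the atom of $P$ that contains $V^jq$.

Let $S_0(x,i):=(Sx,i+1)$ on $X\times\Z/\ell\Z$, with Koopman operator $U_0$.
Put $\phi_{j,q}:=\sqrt\ell\,1_{V^jq\times\{0\}}$. The spectral measure
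$\beta_q$ of $\phi_{j,q}$ does not depend on $j$, since its Fourier coefficient
is $\mu(q\cap V^{-n}q)$ at $n\ell$ and $0$ off $\ell\Z$. The probability
$\beta:=\sum_q\beta_q$ is symmetric. It is singular because $S$ has singular
spectrum. Since $\|\beta_q\|=\mu(q)$, the choice of $J$ gives
\begin{equation}\label{equal}
J^{-1}\sum_{j,q:\ p(j,q)=p}\beta_q\approx\mu(p)\beta\qquad\text{for each }p\in P.
\end{equation}

As $Q$ increases to the partition into points, $\beta\to\lambda$ weakly,
because $V$ is aperiodic. Fix $Q$ so fine that \eqref{colors} holds with
$\beta$ in place of $\lambda$, and so that the following are negligible: the
weak distance from $\beta$ to $\lambda$, the integral
$\int\mathcal E\,d\beta$, and the $\beta$-measure of the set of jumps of the
$G_c$.

\emph{Step 4. The model.} Let $\pi_j$, $0\le j<J$, be absolutely continuous
probabilities on $\T^Q\times\T^r$ supported near $0$. They are chosen in
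Step~5. A point of $Z$ is $(i,j,\alpha,z,z')$. Here $j$ is uniform and
$\alpha$ has law $\pi_j$. The coordinates $i\in\Z/\ell\Z$ and
$(z,z')\in\T^Q\times\T^r$ are Haar distributed and independent of the rest. The
map $R$ fixes $(j,\alpha)$, adds $1$ to $i$, and adds $\alpha$ to $(z,z')$.

For fixed $(j,z)$, let $t_{j,z}$ equal $\lfloor\Delta z_q\rfloor$ on those
$S_0$-windows that start in $V^jq$. Put
$t:=\tau(z')+t_{j,z}\circ S_0^{\tau(z')}$. Let $g$ be the function
\eqref{window} for $S_0$ and $t_{j,z}$, composed with $S_0^{\tau(z')}$. That
is,
\[
g=U_0^{\tau(z')}\sum_q\bigl(U_0^{\lfloor\Delta z_q\rfloor}-D_\Delta(U_0)\bigr)\,
u_{p(j,q)}(U_0)\,\phi_{j,q}.
\]
Then $\|g-f^t\|<\eps$. By continuity of translations in $L^1$, we have
$\var t<2\Delta/\ell$ if the supports of the $\pi_j$ are small enough. So
$(\wS,g)$ is an $\eps$-model.

Expand $g$ in characters of $(z,z')$. Subtracting $D_\Delta$ removes the terms
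with $n=0$. So the characters that occur are
$\kappa=\kappa(q,n,k):=(n\mathbf e_q,k)$ with $n\ne0$, where $(\mathbf e_q)$ is
the standard basis of $\Z^Q$. They are pairwise distinct. Distinct characters
give orthogonal invariant subspaces, on which $U$ acts as
$e(\kappa\cdot\alpha)U_0$. Thus
\begin{equation}\label{exact}
\Sigma_g=J^{-1}\sum_{j,q}\sum_{n\ne0}\sum_k
\bigl(M_{n,k}H_{p(j,q)}\beta_q\bigr)*\pi_{j,\kappa(q,n,k)},
\end{equation}
where $\pi_{j,\kappa}$ is the law of $\kappa\cdot\alpha$ under $\pi_j$. This
measure is absolutely continuous. As the supports of the $\pi_j$ shrink to $0$,
it tends weakly to a measure which is $\approx F\beta$ by \eqref{equal}. So
(iii) holds.

\emph{Step 5. The law of the rotation.} The vectors $\kappa(q,n,k)$ with
$(n,k)\in\Lambda$ are primitive. So two distinct ones are proportional only if
they are opposite. Apply Coloring Lemma, with negligible error, to one vector
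from each opposite pair. For each $j$ use the weights
$w_{p(j,q),c}(\theta_k)$, and let $a$ be the resulting random lattice point.
Since $\theta_{-k}=\theta_k$ and the measures $\rho_{i,c}$ are symmetric, the
conclusion holds for the opposite vectors too. The uniform distribution on the
cube is invariant under permutations of coordinates. So $\rho_{i,c}$ depends on
$(n,k,c)$ but not on $q$.

Since $\beta$ is singular, Fubini's theorem gives $\beta\perp\beta*\delta_x$
for $\lambda$-a.e.\ $x$. So we can choose a very small $\vartheta>0$ such that
the measures $\beta*\delta_{\vartheta v}$, $v\in\Z$, are mutually singular. Let
$\pi_j$ be the law of $\vartheta a+\alpha'$, where $\alpha'$ is independent of
$a$ and uniform in a still smaller cube centered at $0$. Let $\rho_{n,k,c}$ be
the image of $\rho_{i,c}$ under $v\mapsto\vartheta v$, convolved with the law
of $\kappa\cdot\alpha'$. It is symmetric, does not depend on $q$, and has mass
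negligibly different from $1$. Moreover,
\[
\pi_{j,\kappa(q,n,k)}\approx\sum_cw_{p(j,q),c}(\theta_k)\rho_{n,k,c},
\qquad(n,k)\in\Lambda.
\]
Substitute this into \eqref{exact}. Using \eqref{equal} and the smallness of
$\int\mathcal E\,d\beta$, we get
\[
\Sigma_g\approx\sum_c\sum_{(n,k)\in\Lambda}(M_{n,k}F_c\,\beta)*\rho_{n,k,c}.
\]
Replacing $F_c$ by $G_c$ changes the right-hand side by at most
$\Gamma^\ell(S,f)+\gamma/2$ plus a negligible amount. The measures
$\rho_{n,k,c}$ are supported very near $0$, and the jumps of $G_c$ have
negligible $\beta$-measure. So we may then take $G_c$ out of the convolution at
negligible cost. We arrive at
\[
\sum_cG_c\,\nu_c,\qquad\text{where }
\nu_c:=\sum_{(n,k)\in\Lambda}(M_{n,k}\beta)*\rho_{n,k,c}.
\]

The measures $\nu_c$ are symmetric. If $\alpha'$ were $0$, then $\nu_c$ would
be absolutely continuous with respect to
$\sum_{\chi(v)=c}2^{-|v|}\beta*\delta_{\vartheta v}$. The $\nu_c$ would then be
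singular and mutually singular. Hence there are disjoint symmetric open sets
$W_c$, of total Lebesgue measure less than $\gamma$, such that
$\nu_c(\T\setminus W_c)$ is negligible once the cube for $\alpha'$ is small
enough. The measure $\Sigma:=\sum_cG_c1_{W_c}\nu_c$ is good and satisfies (i)
and (ii).
\end{proof}

To obtain mixing we use an averaging device familiar from constructions of thin
measures with small Fourier coefficients (cf.\ \cite{Ko}). Put
$\|\Sigma\|_*:=\sup_n\|\widehat\Sigma(n)\|$. Then $\|\Sigma\|_*\le\|\Sigma\|$.

\begin{lemma}\label{mix}
In Lemma~\ref{sort}, condition \textup{(iii)} can be replaced by
$\|\Sigma_g-F\lambda\|_*<\gamma$.
\end{lemma}

\begin{proof}
Fix a large $s$. Apply Lemma~\ref{sort} successively, with errors less than
$\gamma/(2s)$, to obtain models $g_1,\dots,g_s$ and good measures
$\Sigma_1,\dots,\Sigma_s$ carried by symmetric sets $W_1,\dots,W_s$. By (iii)
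and the Riemann--Lebesgue lemma, we can choose them together with integers
$N_1<\dots<N_{s+1}$ so that
\[
\|\widehat\Sigma_{g_i}(n)-\widehat F(n)\|<\gamma/2\quad\text{unless }
N_i<|n|\le N_{i+1}.
\]
Good measures are absolutely continuous. So by (ii) we can also arrange that
the restriction of $\Sigma_i$ to $\bigcup_{i'>i}W_{i'}$ has norm less than
$\gamma/2$. Delete these restrictions. The resulting measures are mutually
singular, so their average $\Sigma$ is good.

The disjoint union of the $s$ models, with equal weights, is an $\eps$-model
with spectral matrix $s^{-1}\sum_i\Sigma_{g_i}$. Together with $\Sigma$ it
satisfies (i) and (ii). For each $n$ at most one index $i$ is exceptional, and
$\|g_i\|\le\|f\|+1$. This gives the required bound if $s$ is large.
\end{proof}

An \emph{$m$-sequence with measure $\sigma$} is a sequence $(S_n,b_n)$, with
$(S_n)$ uniformly ergodic in $\cK$ and $b_n:X\to\R^m$, which converges to a
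process with spectral matrix $\Pi_m\sigma$, where $\sigma\ll\lambda$.

\begin{prop}\label{step}
Suppose that $T$ has no countable Lebesgue component. Let $(S_n,b_n)$ be an
$m$-sequence with measure $\sigma$, let $h\in L^2_0(X,\mu)$ be real and
bounded, and let $\eps>0$. For each large $n$ there are an $(m+1)$-sequence
$(S_i',b_i')$ with measure $\sigma'$ and a row $p$ of trigonometric polynomials
such that, for all $i$,
\begin{enumerate}
\item[(a)] $d(S_i',S_n)<\eps$, and the vector of the first $m$ coordinates of
$b_i'$ is within $\eps$ of $b_n$;
\item[(b)] $\|h-p(U_{S_i'})b_i'\|<\eps$;
\item[(c)] $\|\sigma'-\sigma\|_*<\eps$, and $\sigma'$ is carried by a set of
Lebesgue measure less than $\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eta>0$ be small. We write $o(1)$ for quantities that tend to $0$ with
$\eta$, uniformly in all later choices. Let $\sigma=s\lambda$.

By uniform integrability there are uniformly bounded simple functions $f_n$
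with $\|f_n-(b_n,h)\|<\eta$. By uniform ergodicity and since
$\sigma\ll\lambda$, there is $\Delta$ with
$\limsup_n\|D_\Delta(U_{S_n})(b_n,h)\|<\eta$. Choose $\ell$ such that
$(s\Pi_m)*K_\ell$ is within $\eta$ of $s\Pi_m$ in $L^1$, and such that
$(\Delta,\ell)$ is $3\eta$-admissible for $(S_n,f_n)$ for all large $n$.

Fix a large $n$. By Proposition~\ref{generic}, choose a weakly mixing $S$ very
close to $S_n$. Let $(\wS,g)$ be the $3\eta$-model of $(S,f_n)$ from
Lemma~\ref{clt}, with spectral density $F$. The upper left block of $F$ is
within $o(1)$ of $s\Pi_m$ in $L^1$. Lemmas~\ref{clt} and~\ref{gauss}, dominated
convergence and the Cauchy--Schwarz inequality give
\[
\lim_{\ell'\to\infty}\Gamma^{\ell'}(\wS,g)=o(1).
\]
The function $g$ is bounded and $F$ is continuous. So we can choose an
$\eta$-admissible pair $(\Delta',\ell')$ for $(\wS,g)$ such that
\[
\Gamma^{\ell'}(\wS,g)=o(1),\qquad
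\bigl\|(1-|D_{\Delta'}|^2)(\Sigma_g*K_{\ell'})-F\bigr\|_{L^1}<\eta.
\]
These conditions and admissibility pass to the approximants given by
Lemma~\ref{model}. They also survive a small change of the transformation. By
Proposition~\ref{generic}, they therefore hold for a pair $(S',f')$ within
$o(1)$ of $(S_n,(b_n,h))$, where $f'$ is simple and $S'$ is weakly mixing with
singular spectrum.

Apply Lemma~\ref{mix} to $(S',f')$ with $\gamma=\eta$, and then apply
Lemma~\ref{correct}. We obtain an $o(1)$-model $(b',h')$ of $(S',f')$ whose
spectral matrix is good. This matrix is carried by a set of Lebesgue measure
less than $\eta$, and is within $o(1)$ of $F\lambda$ in the norm $\|\cdot\|_*$.
Thus $\Sigma_{b'}=\Pi_m\sigma'$, where $\sigma'$ satisfies (c) for small
$\eta$. Also $\|h'-p(U)b'\|<\eta$ for some row $p$ of trigonometric
polynomials.

Append to $b'$ an independent centered Gaussian process with spectral measure
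$1_{\Theta_{m+1}}\sigma'$, and append $0$ to $p$. Apply Lemma~\ref{model},
carrying the new coordinate along, and discard finitely many terms. This gives
the required sequence if $\eta$ is small.
\end{proof}

\section{Proof of Main Theorem}

We first realize $E$ in $\cK(T)$ and then pass to induced transformations.

\begin{prop}\label{singular}
If $T$ has no countable Lebesgue component, then $\cK(T)$ contains a mixing
transformation $S$ with singular spectrum and $\cM(S)=E$.
\end{prop}

\begin{proof}
Let $(h_m)$ be a sequence of bounded real functions with zero mean, every tail
of which is dense in the real part of $L^2_0(X,\mu)$. We start from the
constant $1$-sequence $(T,0)$ with measure $\sigma_1=0$.

Suppose that an $m$-sequence with measure $\sigma_m$ is given. Choose
$\eps_m<2^{-m}$ and apply Proposition~\ref{step} to $h_m$ and $\eps_m$. Apply
it at a term $(S^{(m)},b^{(m)})$ so far out that the Fourier coefficients of
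order at most $m$ of its spectral matrix are within $1/m$ of those of
$\Pi_m\sigma_m$. We obtain an $(m+1)$-sequence with measure $\sigma_{m+1}$ and
a row $p_m$. By (c) there is a continuous $\varphi_m:\T\to[0,1]$ with
\[
\int\varphi_m\,d\lambda<\eps_m,\qquad\int(1-\varphi_m)\,d\sigma_{m+1}<\eps_m.
\]
We choose the later $\eps_k$ so small that $\delta_m:=\sum_{k>m}\eps_k$ has two
properties:
\begin{itemize}
\item[---] $\|h_m-p_m(U_S)b\|<2\eps_m$ whenever $(S,b)$ is within $\delta_m$ of
a term of the $(m+1)$-sequence. This is possible by (b) and uniform
integrability.
\item[---] $\int(1-\varphi_m)\,d\sigma<2\eps_m$ for each positive $\sigma$ with
$\|\sigma-\sigma_{m+1}\|_*\le\delta_m$.
\end{itemize}

By (a), $S^{(m)}$ converges to some $S\in\cK$, and the $j$-th coordinate of
$b^{(m)}$ converges in $L^2$ to some function $b_j$. By (c), $\sigma_m$
converges in the norm $\|\cdot\|_*$ to a positive measure $\sigma$. Hence
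$\widehat\sigma(n)\to0$, and in particular $\sigma$ is non-atomic. It is
singular, since $\varphi_m\to0$ $\lambda$-a.e.\ while $\varphi_m\to1$
$\sigma$-a.e.

As $\sigma$ is non-atomic, $\Pi_k\sigma_m\to\Pi_k\sigma$ weakly for each $k$.
So the spectral matrix of $(b_1,\dots,b_k)$ under $S$ is $\Pi_k\sigma$. Thus
the cyclic subspaces of the $b_j$ are mutually orthogonal subspaces of
$L^2_0(X,\mu)$, with spectral measures $1_{\Theta_j}\sigma$. Their sum comes
within $2\eps_m$ of $h_m$ for every $m$, so it is all of $L^2_0(X,\mu)$.

Therefore $S$ is mixing, its maximal spectral type is $\sigma$, and its
multiplicity function is $\sum_j1_{\Theta_j}$. By the Rokhlin lemma, the
maximal spectral type of an aperiodic transformation has full support. Hence
$\cM(S)=E$.
\end{proof}

For part (ii) we need a relative form of the main result of \cite{dR}. A
function $g$ is \emph{$C$-bounded over} a measurable map $y$ if
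\begin{equation}\label{bessel}
\E\Bigl(\bigl|\sum_ic_iU^ig\bigr|^2\Bigm|y\Bigr)\le C\sum_i|c_i|^2
\end{equation}
for all finitely supported sequences $(c_i)$. It is \emph{bounded over} $y$ if
this holds for some $C$.

\begin{prop}\label{relative}
For every ergodic $T$ there is $T'\in\cK(T)$ with a factor map $\pi$ onto an
infinite odometer such that the $\pi$-measurable functions and the functions
bounded over $\pi$ together span a dense subspace of $L^2(X,\mu)$.
\end{prop}

\begin{proof}
Let $f^{(0)}=0,f^{(1)},\dots$ be simple real functions, every tail of the
sequence being dense in the real part of $L^2(X,\mu)$. We view $\Z/q\Z$ as a
subset of the plane. At stage $k$ we will have an \emph{ergodic} process
$(\wS,(y,g,h))$, with $(y,g,h)$ simple, and a sequence
$(S_n,(y_n,g_n,h_n))\Rightarrow(\wS,(y,g,h))$, with $S_n\in\cK$ and with values
in the range of $(y,g,h)$. They will satisfy the following:
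\begin{itemize}
\item[---] $y$ takes values in $\Z/q_k\Z$ and $y\circ\wS=y+1$;
\item[---] $g=(g^1,\dots,g^k)$, and $g^j$ is $C$-bounded over $y$ for some
$C<C_j$, where $C_j$ is fixed at stage $j$;
\item[---] $\|h_n-f^{(k)}\|<2^{-k}$.
\end{itemize}
At stage $0$ take $q_0=1$, $S_n=\wS=T$ and $h_n=h=0$.

We pass to stage $k+1$. Put $q:=q_k$ and $\phi_k(y):=\E(h\mid y)$. Append
$g^{k+1}:=h-\phi_k(y)$ to $g$, and append $h_n-\phi_k(y_n)$ to $g_n$. Then
$\|D_\Delta(U^q)g\|\to0$ as $\Delta\to\infty$. For the old coordinates this
follows from \eqref{bessel}. For the new one it holds because, by ergodicity,
the $\wS^q$-invariant functions are functions of $y$.

Given $\eps>0$, choose successively a large $\Delta$, a large multiple $\ell$
of $q$, a large $n$, and a weakly mixing $S$ very close to $S_n$. Multiply $S$
by the system $R$ of Lemma~\ref{clt}. The product is ergodic. Let $y'$ be the
coordinate in $\Z/\ell\Z$, and let $\omega\in\{0,\dots,\Delta-1\}$ be the
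independent label of the current window. On a window starting at $x$ put
$t:=t_0+q\omega$, where $0\le t_0<q$ and $t_0\equiv-y_n(x)\pmod q$. Set
\[
g':=g_n^t-\E_\omega g_n^t,\qquad h':=(f^{(k+1)})^t.
\]
We have $\var t\le q\Delta/\ell$ and
$\|\E_\omega g_n^t\|\le\sqrt q\,\|D_\Delta(U^q)g_n\|$. Also
$y_n^t=y'\bmod q$ with probability tending to $1$ as $n\to\infty$. So
$(y'\bmod q,g',h')$ is an $\eps$-model of $(S,(y_n,g_n,f^{(k+1)}))$.

Given $x$ and $y'$, the values of $g'$ on different windows are independent and
centered. So it suffices to check \eqref{bessel} for $g'^j$ over $y'$ on one
window. There the left-hand side is at most
$\E|\sum_{0\le i<\ell}c_ig_n^j(S^{i+t}x)|^2$. In the process of stage $k$, the
shift by $t_0+q\omega$ maps each level set of $y$ onto $\{y=0\}$. So, as
$n\to\infty$, this quadratic form in $\ell$ variables tends to
\[
\E\Bigl(\bigl|\sum_{0\le i<\ell}c_iU^ig^j\bigr|^2\Bigm|y=0\Bigr).
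\]
Hence, for $j\le k$ and $n$ large, $g'^j$ is $C$-bounded over $y'$ with
$C<C_j$. For $j=k+1$, any $C_{k+1}>\ell\|g^{k+1}\|_\infty^2$ will do. Put
$q_{k+1}:=\ell$ and apply Lemma~\ref{model}, carrying $y'$ along. This
completes stage $k+1$.

Let $\eps$ decrease fast enough with $k$. Choose each $n$ so large that the
distributions of the chosen term on $k$ consecutive times are very close to
those of the process of stage $k$. The chosen transformations converge to some
$T'\in\cK$. For each $j$, the functions $y_n\bmod q_j$ converge to a function
$y^{(j)}$ with $y^{(j)}\circ T'=y^{(j)}+1$. These functions define the factor
map $\pi$. The functions $g_n^j$ converge in $L^2$ to a function $g^{(j)}$. It
is $C_j$-bounded over every $y^{(i)}$, and hence over $\pi$ by the martingale
theorem. Finally, $\|f^{(k)}-\phi_k(y^{(k)})-g^{(k+1)}\|\to0$.
\end{proof}

The next fact is standard (see \cite{Ka}, \cite{ORW}). We recall the proof.

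\begin{lemma}\label{induce}
Let $S$ and $T$ be ergodic and $S_C\cong T_D$. If
$0<a:=\mu(A)\mu(D)/\mu(C)<1$, then $S_A\cong T_{A'}$ for some $A'$ with
$\mu(A')=a$.
\end{lemma}

\begin{proof}
Both $S$ and $T$ are towers over $S_C$. Take the tower whose roof is the
maximum of the two roofs. In it, $S_A$ and $T$ are induced on sets $A$ and $B$
whose measures have ratio $a$. Along an orbit, enumerate the visits to $A$ as
$(x_i)$ and the visits to $B$ as $(y_j)$. Let $y_{j(i)}$ be the first visit to
$B$ after $x_i$. By the ergodic theorem,
$k(i):=\max_{i'\le i}(j(i')+i-i')$ is finite. The map $x_i\mapsto y_{k(i)}$
does not depend on the enumerations and is an order preserving injection of $A$
into $B$. It is the required isomorphism.
\end{proof}

\begin{lemma}\label{half}
If $T$ has no countable Lebesgue component, then $T_A$ has singular spectrum
for some $A$ with $\mu(A)=1/2$.
\end{lemma}

\begin{proof}
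Let $S\in\cK$ have singular spectrum, let $y:X\to\{0,1\}$ satisfy
$\mu(y\circ S=y)<\delta$, and let $h$ be simple and real. Such $S$ and $y$
exist by Proposition~\ref{generic} and the Rokhlin lemma. Take $Z=\Z/2\Z$ with
$Rz=z+1$, and let $t(x,z):=(z-y(x))\bmod2$. Then $\var t<\delta$, and
$(z,h^t)$ is an $O_h(\sqrt\delta)$-model of $(S,(y,h))$. Its spectrum is
singular. Fix a continuous $\varphi:\T\to[0,1]$ with
$\int\varphi\,d\lambda<\delta$ and $\int(1-\varphi)\,d\sigma_{h^t}<\delta$.

For every $\delta'>0$, Lemma~\ref{model} and Proposition~\ref{generic} now give
a pair $(S',y')$ within $O_h(\sqrt\delta)$ of $(S,y)$ such that $S'$ has
singular spectrum,
\[
\mu(y'\circ S'=y')<\delta',\qquad
\int(1-\varphi)\,d\sigma_{h,S'}=O_h(\sqrt\delta).
\]
We iterate this, with $h$ running through a sequence whose tails are dense, and
with $\delta$ decreasing so fast that the earlier estimates persist. The limit
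is a pair $(S,y)$ such that $S\in\cK$ has singular spectrum and
$y\circ S=1-y$. The map induced by $S$ on $\{y=0\}$ is a restriction of $S^2$,
so its spectrum is singular. It remains to apply Lemma~\ref{induce}.
\end{proof}

\begin{proof}[Proof of Main Theorem]
(i) Let $T_0$ be Kakutani equivalent to $T$ and have no countable Lebesgue
component. By repeated use of Lemma~\ref{half}, $T_0$ induces transformations
with singular spectrum on sets of arbitrarily small measure. By
Lemma~\ref{induce}, $T_B$ has singular spectrum for some $B$ with $\mu(B)<1$.
Proposition~\ref{singular} gives a mixing $S\in\cK(T_B)$ with singular spectrum
and $\cM(S)=E$. By Lemma~\ref{induce} again, $S\cong T_A$ for some $A$.

(ii) Every $T_A$ has a countable Lebesgue component, so $\infty\in\cM(T_A)$.
Conversely, let $\infty\in E$. Apply Proposition~\ref{relative} to a
transformation induced by $T$ on a set of measure $1/2$. We get $T'$ and a
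factor map $\pi$ onto an odometer $O$. By Proposition~\ref{singular} there is a
mixing $S_0\in\cK(O)$ with singular spectrum and $\cM(S_0)=E$.

Represent $S_0$ as a tower over some $O_B$ with roof $r$, where the base has
the same measure as $B$. Let $S$ be the tower over $T'_{\pi^{-1}B}$ with roof
$r\circ\pi$. Then $S$ is an extension of $S_0$. Two applications of
Lemma~\ref{induce} show that $S\cong T_A$ for some $A$.

Let $g$ be $C$-bounded over $\pi$. Let $\tilde g$ equal $g$ on the base
$\pi^{-1}B$ of the tower and $0$ elsewhere. The point of the factor $S_0$
determines the times at which an $S$-orbit visits the base, as well as the
corresponding $T'$-times. Conditioning on this point, we obtain from
\eqref{bessel} that
\[
\Bigl\|\sum_nc_nU_S^n\tilde g\Bigr\|^2\le C\sum_n|c_n|^2.
\]
So $\sigma_{\tilde g,S}\le C\lambda$.

The functions supported on the base generate the whole $L^2$-space of $S$. By
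Proposition~\ref{relative}, this space is therefore the orthogonal sum of the
$L^2$-space of $S_0$ and a subspace with absolutely continuous spectrum. In
particular, $S$ is mixing. By the hypothesis of (ii), the absolutely continuous
part is Lebesgue of infinite multiplicity. Hence
$\cM(S)=\cM(S_0)\cup\{\infty\}=E$.
\end{proof}

\section{Concluding remarks}

Main Theorem shows that the following properties of a Kakutani class are
equivalent:
\begin{itemize}
\item[---] some member has no countable Lebesgue component;
\item[---] some member has singular spectrum;
\item[---] some member has simple spectrum;
\item[---] each member induces mixing transformations with all non-empty sets
of multiplicities.
\end{itemize}
The realizations in part (i) are mixing of all orders, since by Host's theorem
\cite{Ho} this holds for every mixing transformation with singular spectrum.

One question is left open. The four properties above imply zero entropy, and we
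have neither proved nor disproved the converse. By Main Theorem, the converse
amounts to the statement that every ergodic transformation of zero entropy
induces one without a countable Lebesgue component. If this is true, then the
family of sets $\cM(T_A)$ depends only on whether the entropy of $T$ vanishes.

\end{document}
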